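# Non-vanishing of central $L$-values and toric periods over $S_n$-fields of every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we prove that infinitely many $S_n$-number fields $E$ of degree $n$ satisfy $\zeta_E(\frac12)<0$. This was known for $n\le3$. We also prove non-vanishing over $S_n$-extensions for all Hecke $L$-functions, at every point of the critical strip. Finally, we show that a Weil representation of a unitary group with one non-zero period over an anisotropic maximal torus has non-zero periods over infinitely many generic tori. Consequently, a CM elliptic curve over $\mathbb Q$ of analytic rank zero keeps analytic rank zero over infinitely many totally real $S_n$-fields of each degree.

## 1. Introduction

Let $K/F$ be a quadratic extension of number fields. Borade, Franzel, Girsch, Yao, Yu and Zelingher [B+] determined when a Weil representation of a unitary group has a non-zero period over the maximal torus attached to a degree $n$ extension $E/F$. Apart from local conditions, a central Hecke $L$-value over $KE$ must be non-zero. For the split group $\mathrm{GL}_n$, the corresponding period is Hecke's integral for $\zeta_E(\frac12)$.

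This leaves open whether these values are ever non-zero for generic tori. These are the tori of *$S_n$-extensions*, meaning extensions of degree $n$ whose Galois closure has group $S_n$.

### Previous results

A conjecture of Serre, together with GRH, predicts that $\zeta_E(\frac12)<0$ for every $S_n$-field $E/\mathbb Q$ (see [SST, §1]).

- For $n=2$, Jutila [J] proved non-vanishing for infinitely many fields, and Soundararajan [So] for a positive proportion.
- For $n=3$, Shankar, Södergren and Templier [SST] proved negativity for $\gg X^{64/95-\varepsilon}$ fields of discriminant at most $X$. Ahlquist [Ah] obtains a positive proportion of non-vanishing under GRH.
- For $n\ge4$, I know of no previous proof that $\zeta_E(\frac12)\neq0$ for infinitely many $S_n$-fields.

For the values in [B+], the case $n=2$ is covered by Waldspurger [W1] and Friedberg–Hoffstein [FH]. The values with $n=3$ govern Fourier coefficients of modular forms on $G_2$ [BHLS]. Non-vanishing or rank stability for elliptic curves is known in various cyclic, abelian and metabelian families [MR, FN, PR]. I know of no such non-vanishing theorem for $S_n$-extensions with $n\geq 5$.

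### New results

Fix $n\ge2$. A *local specification* $\Sigma$ consists of a finite set $S$ of places of $F$ and an étale $F_v$-algebra $\mathcal E_v$ of degree $n$ for each $v\in S$. An extension $E$ *satisfies* $\Sigma$ if $E\otimes F_v\cong\mathcal E_v$ for all $v\in S$. In the counts below, $\varepsilon>0$ is arbitrary and $X\to\infty$.

**Theorem A.** *For every $n\ge2$ and every local specification $\Sigma$ over $\mathbb Q$, there are $\gg X^{1/4-\varepsilon}$ $S_n$-fields $E$ satisfying $\Sigma$ with $|\mathrm{disc}\,E|\le X$ and $\zeta_E(\frac12)<0$.*

**Theorem B.** *Let $\chi$ be a unitary Hecke character of a number field $F$, and let $0<\mathrm{Re}\,s_0<1$. Put $\sigma_0=\max(\mathrm{Re}\,s_0,1-\mathrm{Re}\,s_0)$. For every $n\ge2$ and every $\Sigma$, there are $\gg X^{\sigma_0/2-\varepsilon}$ $S_n$-extensions $E/F$ satisfying $\Sigma$, with relative discriminant of norm at most $X$, such that*
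$$\operatorname{ord}_{s=s_0}L(s,\chi\circ\mathrm{Nm}_{E/F})\le\operatorname{ord}_{s=s_0}L(s,\chi).$$

Equivalently, the twisted Artin $L$-function $L(s,\chi\otimes\mathrm{std}_E)$, of degree $n-1$, has no zero at $s_0$.

Now let $\chi$ be a Hecke character of $K$ whose restriction to $\mathbb A_F^\times$ is the quadratic character of $K/F$. For an étale $F$-algebra $E$, put $\chi_E=\chi\circ\mathrm{Nm}_{K\otimes E/K}$.

**Theorem C.** *Let $E_0$ be an étale $F$-algebra of degree $n$, no factor of which contains $K$, with $L(\frac12,\chi_{E_0})\ne0$. Let $\Sigma$ be a specification at finite places. Assume that for each $v\in S$, either $\mathcal E_v\cong E_0\otimes F_v$, or $v$ splits completely in both $K$ and $E_0$.*

*Then infinitely many $S_n$-extensions $E/F$ satisfy $\Sigma$ and have $L(\frac12,\chi_E)\ne0$. Their tori embed in a single unitary group, and one Weil representation of that group has a non-zero period over each of them.*

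If $L(\frac12,\chi)\ne0$, then Theorem C applies in every degree, with $E_0=F^n$.

**Corollary D.** *Let $A/\mathbb Q$ be a CM elliptic curve with $L(A,1)\neq0$. For every $n\ge2$ there are infinitely many totally real $S_n$-fields $E$ with $L(A/E,1)\ne0$ and $A(E)=A(\mathbb Q)$.*

Theorem A also has an automorphic consequence. Yang [Ya, Theorem C] proves that if $F$ has a degree $n$ extension $E$ with $\zeta_E(\frac12)\ne0$, then $L(\frac12,\pi\times\tilde\pi)\ne0$ for some cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$. Theorem A verifies this hypothesis over $\mathbb Q$ for all $n$.

We do not obtain a positive proportion of fields, and for $n=2,3$ the count in Theorem A is weaker than the known ones.

### Method

We sum over matrices instead of fields, and integrate against a theta function or a mirabolic Eisenstein series. The test function is chosen so that, after Poisson summation on matrices, exactly one orbit survives. For Theorems A and B this orbit is regular nilpotent. For Theorem C it is semisimple and belongs to $E_0$. No sieve to maximal orders is needed, because the zeta function of an order is a multiple of that of its field.

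The integral is a Lie algebra version of that of Jacquet and Zagier [JZ]. Related formulas are studied by Cheng [C] and Yang [Ya], and the product $\prod_jL(js,\chi^j)$ already appears in [Ya]. Zeta functions of orders were related to orbital integrals by Yun [Yu], and averaged for $n=2,3$ in [Al, DE]. Isolating one orbit in a Poisson formula is a device used by Waldspurger [W2].

## 2. Local integrals

Put $N=n(n-1)/2$. In §§2–5, $G=\mathrm{GL}_n$, $\mathfrak g=M_n$, and $V$ is the space of column vectors. The group $G$ acts on $\mathfrak X=\mathfrak g\times V$ by $g(X,w)=(gXg^{-1},gw)$. Set
$$\Delta(X,w)=\det(X^{n-1}w\,|\cdots|\,Xw\,|\,w).$$
Then $\Delta(g\xi)=\det g\cdot\Delta(\xi)$. We call $\xi$ *cyclic* if $\Delta(\xi)\neq0$.

Let $\mathfrak c$ be the space of monic polynomials of degree $n$. For $p\in\mathfrak c$ put $\xi_p=(C_p,e_n)$, where $C_p$ is the companion matrix of $p$ with $C_pe_j=e_{j-1}$ for $j\ge2$. Then $\Delta(\xi_p)=1$, and $(g,p)\mapsto g\xi_p$ is an isomorphism over $\mathbb Z$ from $G\times\mathfrak c$ onto the cyclic locus.

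Let $k$ be a local field of characteristic $0$, with an additive character $\psi$ and self-dual measure. For a character $\eta:k^\times\to\mathbb C^\times$, write $|\eta|=|\cdot|^{\sigma(\eta)}$ and $\eta^*=|\cdot|\eta^{-1}$. Let $L(\eta)$ and $\gamma(\eta)=\epsilon(\eta,\psi)L(\eta^*)/L(\eta)$ be Tate's factors. Holomorphy in $\eta$ refers to the family $\eta|\cdot|^z$.

Let $\mathcal K$ be the standard maximal compact subgroup of $G(k)$. If $k$ is non-archimedean, we give $\mathcal K$ volume $1$. For a Schwartz function $\Psi$ on $\mathfrak X(k)$, define
$$O_p(\Psi,\eta)=\int_{G(k)}\Psi(g\xi_p)\eta(\det g)\,dg,\qquad J(\Psi,\eta)=\int_{\mathfrak c(k)}O_p(\Psi,\eta)\,dp .$$
We write $\xi_0$ and $O_0$ when $p=x^n$.

A matrix has *type* $\mathcal E$ if its characteristic polynomial $p$ is separable and $k[x]/(p)\cong\mathcal E$. Each type is an open set, stable under conjugation, transposition and scaling. We use three elementary facts.

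**(L1)** For separable $p$, the integral $O_p$ converges absolutely and is holomorphic for $\sigma(\eta)>0$. Indeed, the orbit of $C_p$ is closed, and the integral over its centralizer is a Tate integral for $\eta\circ\mathrm{Nm}$.

**(L2)** Let $k$ be non-archimedean with integers $\mathcal O$, and let $\Psi^\circ$ be the characteristic function of $\mathfrak X(\mathcal O)$. For separable $p\in\mathcal O[x]$ and $R=\mathcal O[x]/(p)$,
$$O_p(\Psi^\circ,|\cdot|^s)=\zeta_R(s):=\sum_{I}[R:I]^{-s},$$
where $I$ runs over the ideals of finite index. Indeed, the integral counts the lattices $\Lambda=g^{-1}\mathcal O^n$ that are fractional ideals containing $R$, with weight $[\Lambda:R]^{-s}$. Since $R$ is Gorenstein, $\Lambda\mapsto(R:\Lambda)$ matches these with the ideals of the same index.

**(L3)** Given $\mathcal E$ and $\eta$ with $\sigma(\eta)>0$, there is $\Psi=f\otimes\Phi\ge0$ with $f$ supported on type $\mathcal E$ and $J(\Psi,\eta)\ne0$. Take a small bump function around a suitable $\xi_p$.

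Define the Fourier transform by
$$\widehat\Psi(Y,w')=\int\Psi(X,w)\,\psi(\operatorname{tr}XY^t+w^tw')\,dX\,dw.$$
Put $\Psi^\eta(\xi)=\int_{\mathcal K}\Psi(\kappa\xi)\eta(\det\kappa)\,d\kappa$. Let $\mathfrak n$ be the space of strictly upper triangular matrices.

**Lemma 2.1.** (a) *Let $y\in k^n$, $p=\prod(x-y_i)$, $\sigma(\eta)\ge1$ and $\rho=\eta|\cdot|^{-1}$. Writing $Z=\mathrm{diag}(y)+U$, we have*
$$O_p(\Psi,\eta)=c\int_{\mathfrak n\times V}\Psi^\eta(Z,w)\,\rho(\Delta(Z,w))\,dU\,dw,$$
*where $c>0$ depends only on the measures.*

(b) *The integral $J(\Psi,\eta)$ converges absolutely for $\sigma(\eta)>0$. After meromorphic continuation,*
$$O_0(\widehat\Psi,\eta^*)=\prod_{j=1}^n\gamma(\eta^j)\cdot J(\Psi,\eta).\tag{1}$$
*For unramified $\eta$ and $\psi$, we have $J(\Psi^\circ,\eta)=\prod_{j=1}^nL(\eta^j)$.*

*Proof.* Let $B$ and $B^-$ be the upper and lower triangular groups. For either group, write $g=\kappa b$ and $dg=c\,d\kappa\,d_rb$, where $d_rb$ comes from a right invariant volume form over $\mathbb Z$. The constant $c$ is the same for both, since they are conjugate by a permutation matrix.

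(a) Put $u_i=\prod_{m>i}(Z-y_m)w$. Then $u_i\in\langle e_1,\dots,e_i\rangle$ and $Zu_i=y_iu_i+u_{i-1}$. So $b=(u_1|\cdots|u_n)$ is upper triangular, and
$$\Delta(Z,w)=\det b=\prod_i(u_i)_i.\tag{2}$$
If this is non-zero, then $(Z,w)=b\xi'$, where $\xi'=(\mathrm{diag}(y)+C_{x^n},e_n)\in\mathrm{SL}_n\,\xi_p$.

Thus $b\mapsto b\xi'$ is an isomorphism over $\mathbb Z[y]$ from $B$ onto the cyclic pairs $(Z,w)$. The forms $dU\,dw$ and $\det b\cdot d_rb$ transform alike under left multiplication by $B$. They therefore differ by a unit of $\mathbb Z[y]$, which is $\pm1$. This proves (a).

(b) Let $\mathfrak h\subset\mathfrak X$ be the $B^-$-stable subspace defined by $X_{ij}=0$ for $j\ge i+2$ and $w\in ke_n$. Put $t_j=X_{j,j+1}$ for $j<n$, and $t_n=w_n$.

On $\mathfrak h$, the matrix defining $\Delta$ is lower triangular, and $\Delta=\prod t_j^j$. Hence $(b,p)\mapsto b\xi_p$ identifies $B^-\times\mathfrak c$ with the cyclic locus of $\mathfrak h$. As in (a), the form $d\xi/\prod t_j$ on $\mathfrak h$ corresponds to $\pm d_rb\,dp$. Therefore
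$$J(\Psi,\eta)=c\int_{k^n}h(t)\prod_j\eta^j(t_j)\frac{dt_j}{|t_j|},$$
where the Schwartz function $h$ is the integral of $\Psi^\eta|_{\mathfrak h}$ over the remaining coordinates. This proves convergence. It also gives the unramified value, for then $h=1_{\mathcal O^n}$ and $c=(1-q^{-1})^{-n}$, with $q$ the size of the residue field.

By (2), we also have $\Delta=\prod t_j^j$ on $\mathfrak n\times V$. This space is the direct sum of $\mathfrak h^\perp$ and the $t$-coordinate space. Moreover $(\widehat\Psi)^{\eta^*}=\widehat{\Psi^\eta}$, and the integral of this function over $t+\mathfrak h^\perp$ is $\hat h(t)$. So (a) gives, for $\sigma(\eta)\le0$,
$$O_0(\widehat\Psi,\eta^*)=c\int_{k^n}\hat h(t)\prod_j\eta^{-j}(t_j)\,dt_j .$$
Tate's local functional equation in each variable yields (1). ∎

## 3. A mean value formula

Let $F$ be a number field of degree $d$, with adeles $\mathbb A$, and let $\psi$ be a non-trivial character of $\mathbb A/F$. Let $\chi$ be a unitary Hecke character, $\eta=\chi|\cdot|^s$ and $\sigma=\mathrm{Re}\,s$.

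Consider Schwartz functions $\Psi=\bigotimes\Psi_v$ on $\mathfrak X(\mathbb A)$ with $\Psi_\infty=f_\infty\otimes\Phi_\infty$. Each is a finite sum of functions $f\otimes\Phi$. We give formulas for these and extend by linearity.

The mirabolic Eisenstein series is defined for $\sigma>1$ by
$$\mathrm{Eis}(g,\Phi,\eta)=\eta(\det g)^{-1}\int_{F^\times\backslash\mathbb A^\times}\sum_{0\neq w\in V(F)}\Phi(zg^{-1}w)\,\eta(z)^n\,d^\times z .$$
It continues meromorphically, with at most two poles, which lie on $\sigma=0$ and $\sigma=1$. It satisfies $\mathrm{Eis}(g,\Phi,\eta)=\mathrm{Eis}(g^{-t},\widehat\Phi,\eta^*)$. See [JS, §4].

For irreducible $p\in\mathfrak c(F)$, put $E_p=F[x]/(p)$ and
$$O_p(\Psi,s)=\int_{\mathbb A^\times G(F)\backslash G(\mathbb A)}\ \sum_{\substack{X\in\mathfrak g(F)\\ \mathrm{char}(X)=p}}f(g^{-1}Xg)\,\mathrm{Eis}(g,\Phi,\eta)\,dg .\tag{3}$$
Let $I(\Psi,s)=\sum_pO_p(\Psi,s)$, summed over irreducible $p$.

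For real $H\ge1$, let $\Psi_H$ be obtained by replacing $f_\infty(X)$ by $f_\infty(X/H)$, and put $Q=H^d$. Let $\mathrm{ht}(p)$ be the largest absolute value of a root of $p$ under any complex embedding. If $p_H(x)=H^{-n}p(Hx)$, then $(C_p/H,e_n)$ has characteristic polynomial $p_H$ and $\Delta=H^{-N}$. Hence
$$O_p(\Psi_{H,\infty},\eta_\infty)=\eta_\infty(H)^N\,O_{p_H}(\Psi_\infty,\eta_\infty).\tag{4}$$

Let $M\ge1$ be an integer such that the finite part of $\Psi$ is supported in $M^{-1}\mathfrak X(\widehat{\mathcal O}_F)$. Only polynomials whose roots become integral after multiplication by $M$ contribute to $I$. For $R\geq 1$, there are $O(R^{d(N+n)})$ such polynomials of height at most $R$.

**Lemma 3.1.** *Let $a>1$ and $r>0$. Let $s$ range over a compact subset of $1-a\le\sigma\le a$ that avoids the two poles. Then the integral (3) for $\Psi_H$, with absolute values inserted, is*
$$\ll\|f_\infty\|\,Q^{aN}\,(1+\mathrm{ht}(p)/H)^{-r}.$$
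*Here $\|\cdot\|$ is a Schwartz seminorm, and the bound is uniform in $p$, $H$ and $f_\infty$.*

*Proof.* We may take $|\det g|=1$. Split the integral defining $\mathrm{Eis}$ at $|z|=1$ and apply Poisson summation to the part with $|z|\le1$. This gives
$$|\mathrm{Eis}(g,\Phi,\eta)|\ll\mathrm{Eis}(g,\Phi_0,|\cdot|^a)+\mathrm{Eis}(g^{-t},\Phi_0,|\cdot|^a)+1$$
for any Schwartz function $\Phi_0\ge|\Phi|+|\widehat\Phi|$. If $\Phi_0\ge1$ on a large enough compact set, Minkowski's theorem shows that the first term is $\gg1$. We may then omit the last term.

Since $p$ is irreducible, every $w\neq0$ is cyclic for $X$, and the pairs $(X,w)$ form one free $G(F)$-orbit. After unfolding, it suffices to bound $\prod_vO_p(\Psi'_{H,v},|\cdot|^a)$, where $\Psi'$ is $|f|\otimes\Phi_0$ or $|f^t|\otimes\Phi_0$ and $f^t(X)=f(X^t)$.

*Finite places.* After scaling by a fixed integer, (L2) bounds their product by $O(\zeta_R(a))$ for a monogenic order $R=\mathcal O_F[x]/(p')$. Each local ring of $R$ at a maximal ideal is a quotient of a regular local ring of dimension two. By Lustig's formula [L], such a regular ring with residue field of size $q$ has ideal zeta function $\prod_{j\ge1}(1-q^{j-1-js})^{-1}$. At most $n$ maximal ideals of $R$ lie over each prime of $F$. Hence
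$$\zeta_R(a)\le\prod_{j\ge1}\zeta_F(1+j(a-1))^n<\infty,$$
uniformly in $p$.

*Infinite places.* Equation (4) supplies the factor $Q^{aN}$ and reduces us to $H=1$. We have $O_p(\Psi',|\cdot|^a)=O_p(\Psi'|\Delta|^{a-1},|\cdot|)$. On the cyclic locus, $dX\,dw$ is a constant multiple of $|\det g|\,dg\,dp$. Thus $O_p(f_1\otimes\Phi_1,|\cdot|)$ is, up to a constant, the density of the push-forward of $f_1\Phi_1\,dX\,dw$ to $\mathfrak c$. By Weyl's integration formula it equals
$$\mathrm{const}\cdot\int_V\Phi_1\cdot|\mathrm{disc}\,p|^{1/2}\int_{G/T}f_1(gC_pg^{-1})\,dg,$$
where $T$ is the centralizer of $C_p$.

By Harish-Chandra [HC], these normalized orbital integrals are bounded, uniformly in $p$, by a Schwartz seminorm of $f_1$. They are therefore bounded for $f_1=(1+\|X\|^2)^{-r'}$ with $r'$ large. Both $|\Delta|^{a-1}$ and $(1+\mathrm{ht}(p))^r$ grow polynomially in $(X,w)$, so the lemma follows. ∎

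Thus $O_p$ and $I$ are holomorphic away from the two poles. Unfolding for $\sigma>1$ and using (L1) and (L2), we find for $\sigma>0$ that
$$O_p(\Psi,s)=L^{S'}(s,\chi\circ\mathrm{Nm}_{E_p/F})\prod_{v\in S'}O_p(\Psi_v,\eta_v),\tag{5}$$
where $S'$ is any large enough finite set of places. Similarly, define
$$J(\Psi,s)=\prod_{j=1}^nL^{S'}(js,\chi^j)\prod_{v\in S'}J(\Psi_v,\eta_v).$$
By (4),
$$J(\Psi_H,s)=\chi_\infty(H)^N\,Q^{N+n+Ns}\,J(\Psi,s).\tag{6}$$

Let $\mathcal Z\subset\mathfrak X$ be the closed set of non-cyclic pairs $(Y,w)$ with $Y$ nilpotent.

**Proposition 3.2.** *Suppose that*

1. *at some finite place, $\Psi_v=f_v\otimes\Phi_v$ with $f_v$ supported on a type that is a field;*
2. *at some other finite place $v_0$, the function $\widehat\Psi_{v_0}$ vanishes on $\mathcal Z$.*

*Then, as $H\to\infty$,*
$$I(\Psi_H,s)=J(\Psi_H,s)+O(H^{-\infty}).$$
*This holds uniformly on compact subsets of $0<\sigma<1$ that avoid the poles of $\prod_jL(js,\chi^j)$.*

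*Proof.* By condition 1, reducible characteristic polynomials contribute nothing, so we may sum over all $X\in\mathfrak g(F)$. Apply Poisson summation on $\mathfrak g$ and the functional equation of $\mathrm{Eis}$, and substitute $g\mapsto g^{-t}$. For $\sigma<0$ this gives
$$I(\Psi_H,s)=\int_{G(F)\backslash G(\mathbb A)}\ \sum_{Y\in\mathfrak g(F)}\ \sum_{0\neq w\in V(F)}\widehat{\Psi_H}\big(g^{-1}(Y,w)\big)\,\eta^*(\det g)^{-1}\,dg .$$

Suppose first that $\hat f_\infty$ is supported in the ball of radius $\delta H$, where $\delta>0$ is small in terms of the finite part of $\Psi$. Then $\widehat{\Psi_H}$ is supported on $\|Y_\infty\|\le\delta$. In a non-zero term, the non-leading coefficients of $\mathrm{char}(Y)$ lie in a fixed fractional ideal and are small at every infinite place. So they vanish, and $Y$ is nilpotent.

By condition 2, $(Y,w)$ is cyclic, so it lies in the free orbit $G(F)\xi_0$. Therefore
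$$I(\Psi_H,s)=\prod_vO_0\big((\widehat{\Psi_H})_v,\eta_v^*\big).$$
The unfolding is justified by Lemma 2.1: the unramified factors are $\prod_jL_v(1-js,\chi^{-j})$, so everything converges absolutely for $\sigma<0$. By (1) and the functional equations of the $L(js,\chi^j)$, the product equals $J(\Psi_H,s)$. By continuation, $I(\Psi_H,s)=J(\Psi_H,s)$ for all $s$.

In general, cut off $\hat f_\infty$ smoothly at radius $\delta H$. This changes $f_\infty$ by $O(H^{-\infty})$ in every Schwartz seminorm. By Lemmas 3.1 and 2.1, it changes $I(\Psi_H,s)$ and $J(\Psi_H,s)$ by $O(H^{-\infty})$. ∎

The next lemma turns a lower bound for a sum over polynomials into a count of fields.

**Lemma 3.3.** *Let $m\ge0$ and $0<\sigma_0=\mathrm{Re}\,s_0<1$. Suppose that $\mathcal P$ is a set of irreducible polynomials with*
$$\sum_{p\in\mathcal P}|\partial_s^mO_p(\Psi_H,s_0)|\gg Q^{N+n+N\sigma_0}$$
*for all large $H$ in some increasing geometric progression. Then $\gg X^{\sigma_0/2-\varepsilon}$ distinct fields $E_p$ with $p\in\mathcal P$ have relative discriminant of norm at most $X$.*

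*Proof.* Here $\varepsilon$ may change from line to line. By Lemma 3.1 and Cauchy's estimate, each term is $O(Q^{N+\varepsilon})$, and the terms with $\mathrm{ht}(p)>R=H^{1+\varepsilon}$ are negligible. So $\mathcal P$ contains $\gg Q^{n+N\sigma_0-\varepsilon}$ contributing polynomials of height at most $R$.

Two distinct algebraic integers differ by at least $1$ under some embedding. Hence $M^{-1}\mathcal O_E$ has $O(R^{dn})$ elements with all conjugates bounded by $R$, uniformly in $E$. We therefore get $\gg Q^{N\sigma_0-\varepsilon}$ distinct fields. Each has relative discriminant of norm $O(R^{2Nd})=O(Q^{2N+\varepsilon})$. ∎

## 4. Proof of Theorem B

By the functional equation, we may assume $\frac12\le\mathrm{Re}\,s_0<1$.

Add three finite places to $S$, with unramified algebras of cycle types $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$. Every degree $n$ algebra satisfying $\Sigma$ is now an $S_n$-extension, since a doubly transitive group containing a transposition is $S_n$. Enlarge $S$ further, with arbitrary algebras, so that it contains the infinite places and those where $\chi$ or $\psi$ ramifies.

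For $v\in S$, use (L3) to choose $\Psi_v$ supported on type $\mathcal E_v$, with $J(\Psi_v,\eta_v)\ne0$ at $s_0$.

Choose a finite place $v_0\notin S$, with uniformizer $\varpi$ and residue field of size $q$. If $\mathrm{Re}\,s_0=\frac12$ and $\nu=\chi^2|\cdot|^{2s_0-1}$ is non-trivial, choose $v_0$ so that $\nu(\varpi)\ne1$. Let $\widehat\Psi_{v_0}$ be the characteristic function of $\xi_0+\varpi\mathfrak X(\mathcal O_{v_0})$. At all other places take $\Psi^\circ$. Both conditions of Proposition 3.2 hold.

We have $g\xi_0\equiv\xi_0\pmod\varpi$ exactly when $g\equiv1\pmod\varpi$. So $O_0(\widehat\Psi_{v_0},\eta_{v_0}^*)$ is a positive constant. By (1),
$$J(\Psi,s)=b(s)\prod_{j=1}^nL^S(js,\chi^j)\big(1-\chi(\varpi)^{-j}q^{js-1}\big),$$
where $b$ is holomorphic and non-zero at $s_0$. Consider the factors at $s_0$.

- The factor with $j=1$ has order $m=\operatorname{ord}_{s_0}L(s,\chi)$.
- The factors with $\mathrm{Re}(js_0)>1$ are finite and non-zero.
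- The only other case is $j=2$ and $\mathrm{Re}\,s_0=\frac12$. If $\nu\ne1$, the factor is $L^S(1,\nu)(1-\nu(\varpi)^{-1})\neq0$. If $\nu=1$, a simple pole cancels a simple zero.

So $J(\Psi,s)$ is holomorphic at $s_0$, with a zero of order exactly $m$. Apply Proposition 3.2 on a small circle around $s_0$. By Cauchy's formula and (6),
$$|\partial_s^mI(\Psi_H,s_0)|\gg Q^{N+n+N\sigma_0}.$$

If $\partial_s^mO_p(\Psi_H,s_0)\ne0$, then $E_p$ satisfies $\Sigma$. By (5) and (L1), we also have $\operatorname{ord}_{s_0}L(s,\chi\circ\mathrm{Nm}_{E_p/F})\le m$. Lemma 3.3 completes the proof. ∎

## 5. Proof of Theorem A

To detect a sign we need $\Psi\ge0$, and we cannot keep the function $\Psi_{v_0}$ of §4. Instead we remove the contribution of $\mathcal Z$ by a difference operator in $H$.

### Nilpotent orbits

Let $k=\mathbb Q_\ell$, and consider pairs $\xi=(Y,w)$ with $Y$ nilpotent. Call $\xi$ *decomposable* if $V=V'\oplus V''$ with both summands $Y$-stable, $w\in V'$ and $V''\ne0$.

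Let $\mathfrak g_Y$ be the centralizer of $Y$, and put $\mathfrak g_\xi=\{Z\in\mathfrak g_Y:Zw=0\}$. For a space on which a given cocharacter acts, let $\mathrm{wt}$ denote the sum of its weights.

**Lemma 5.1.** *There are finitely many orbits of such pairs. For each $\xi$ there is a cocharacter $\lambda$ with $\lambda(t)\xi=(tY,w)$. It can be chosen so that*
$$a_\xi(s)=(1-s)\,\mathrm{wt}(V)+\mathrm{wt}(\mathfrak g_\xi)$$
*satisfies $a_\xi(\frac12)>N/2$ for all indecomposable $\xi$ outside two orbits. These are*

- *the cyclic orbit, of $\xi_0$, with $a_0(s)=(1-s)N$;*
- *the orbit of $\xi_1=(Y,w)$, where $Y$ is regular and $0\ne w\in\ker Y$, with $a_1(s)=sN$.*

*Proof.* We first recall a normal form (compare [AH]). Write $V=\bigoplus V_b$ as a sum of Jordan blocks, with sizes $m_b$ and generators $z_b$. The space $V_w=\mathfrak g_Yw$ is stable under $Y$ and under the projections to the blocks. So $V_w=\bigoplus Y^{l_b}V_b$ for some $0\le l_b\le m_b$.

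The vectors $w$ and $\sum Y^{l_b}z_b$ both generate $V_w$ over $\mathfrak g_Y$. Their $\mathfrak g_Y^\times$-orbits are open and dense in $V_w$, hence equal. We may thus assume $w=\sum Y^{l_b}z_b$. This proves finiteness.

Define $\lambda$ by giving $Y^iz_b$ the weight $i-l_b$, and put $r_b=m_b-l_b$. Then
$$\mathrm{wt}(V)-2\,\mathrm{wt}(V_w)=-\sum_b\left[\binom{l_b+1}2+\binom{r_b}2\right]=\sum_b\left[l_b(r_b-1)-\binom{m_b}2\right].$$
The endomorphisms of $V_b$ commuting with $Y$ have total weight $\binom{m_b}2$. For two blocks of sizes $m\ge m'$, the homomorphisms in both directions have total weight $m'(m-1)$. Also $\mathrm{wt}(\mathfrak g_\xi)=\mathrm{wt}(\mathfrak g_Y)-\mathrm{wt}(V_w)$ and $N=\sum_b\binom{m_b}2+\sum_{\text{pairs}}mm'$. Combining these,
$$2a_\xi(\tfrac12)-N=\sum_bl_b(r_b-1)+\sum_{\text{pairs}}m'(m-2).\tag{7}$$

Let $\xi$ be indecomposable. Then every $r_b\ge1$, since otherwise $V_b$ splits off. Also $m\ge3$ for every pair of blocks. Indeed, for two blocks of size at most $2$, one of the two components of $w$ is the image of the other under a $k[Y]$-homomorphism. A change of basis then removes that component, and its block splits off.

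So (7) is positive unless there is a single block with $l_b=0$ or $r_b=1$. In these two cases $(\mathrm{wt}(V),\mathrm{wt}(\mathfrak g_\xi))$ equals $(N,0)$ and $(-N,N)$, respectively. ∎

Let $\Omega$ be a set of representatives of the indecomposable orbits in $\mathcal Z$. Define $(\tau\Xi)(Y,w)=\Xi(\ell Y,w)$.

**Lemma 5.2.** *For every Schwartz function $\Xi$ on $\mathfrak X(\mathbb Q_\ell)$, the function $\prod_{\xi\in\Omega}(1-\ell^{-a_\xi(s)}\tau)\,\Xi$ is a finite linear combination, with coefficients rational in $\ell^{-s}$, of*

- *Schwartz functions vanishing on $\mathcal Z$, and*
- *functions $\Xi'(g\,\cdot)-|\det g|^{s-1}\Xi'$, with $\Xi'$ Schwartz and $g\in G(\mathbb Q_\ell)$.*

*Proof.* Work with functions valued in the field $\mathbb C(\ell^{-s})$, and take coinvariants with respect to the second kind of relation. We must show that the operator kills the coinvariants of $C_c^\infty(\mathcal Z)$.

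This space has a finite $\tau$-stable filtration by orbits, and taking coinvariants is right exact. So it suffices to compute $\tau$ on the coinvariants of a single orbit $G\xi$. These have dimension at most one. If they are non-zero, they are dual to an equivariant measure $\mu$ on the orbit.

Suppose $\lambda(t)\xi=(t^\delta Y,w)$ with $\delta\in\{0,1\}$. The map $(Y',w')\mapsto\lambda(\ell)^{-1}(\ell^\delta Y',w')$ preserves the orbit and fixes $\xi$. It acts on the tangent space $\mathfrak g/\mathfrak g_\xi$ by $\mathrm{Ad}\,\lambda(\ell)^{-1}$, with determinant $\ell^{\mathrm{wt}(\mathfrak g_\xi)}$. Testing $\mu$ on small neighbourhoods of $\xi$, and using its equivariance, gives
$$\mu\circ\tau^\delta=\ell^{(1-s)\mathrm{wt}(V)+\mathrm{wt}(\mathfrak g_\xi)}\mu .$$

If $\xi$ is decomposable, take $\delta=0$ and let $\lambda$ scale $V''$. Then $\mathrm{wt}(V)\ne0$, which forces $\mu=0$. Otherwise take $\delta=1$ and the cocharacter of Lemma 5.1. Then $\tau$ acts by $\ell^{a_\xi(s)}$. ∎

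### The first moment

Take $F=\mathbb Q$ and $\chi=1$, and enlarge $\Sigma$ as in §4. For $v\in S$ choose non-zero $\Psi_v=f_v\otimes\Phi_v\ge0$, with $f_v$ supported on type $\mathcal E_v$. At finite $v$, make $f_v$ invariant under scaling by $\mathbb Z_v^\times$. Outside $S$ take $\Psi^\circ$. By (5),
$$O_p(\Psi_H,\tfrac12)\ \text{ is a non-negative multiple of }\ \zeta_{E_p}(\tfrac12).\tag{8}$$

Fix a prime $\ell\notin S$. Replacing $\widehat\Psi_\ell$ by $\ell^{-n^2}\tau\widehat\Psi_\ell$ replaces $\Psi_\ell(X,w)$ by $\Psi_\ell(X/\ell,w)$. Multiplication by $\ell$ permutes $\mathfrak g(\mathbb Q)$, so this has the same effect on $I(\Psi_H,s)$ as replacing $H$ by $H/\ell$. The same holds for $J$, by the computation behind (6).

Note that $N+n+Ns=n^2-a_0(s)$. Put
$$b_i(s)=\ell^{-i(n^2-a_0(s))}I(\Psi_{\ell^i},s),\qquad(\mathsf Tb)_i=b_{i-1}.$$
Apply Lemma 5.2 to $\widehat\Psi_\ell$. Proposition 3.2 applies to the functions of the first kind. Those of the second kind contribute zero to both $I$ and $J$, by a change of variable in $g$. Hence, as $i\to\infty$,
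$$\Big(\prod_{\xi\in\Omega}\big(1-\ell^{a_0(s)-a_\xi(s)}\mathsf T\big)\,b(s)\Big)_i\longrightarrow\prod_{\xi\in\Omega}\big(1-\ell^{a_0(s)-a_\xi(s)}\big)\,J(\Psi,s),\tag{9}$$
uniformly on a small circle around $\frac12$.

Here $J(\Psi,s)=\prod_{j=1}^n\zeta^S(js)\prod_{v\in S}J(\Psi_v,|\cdot|^s)$. The factor for $\xi_1$ in (9) is $1-\ell^{(1-2s)N}$. Its product with $\zeta^S(2s)$ is holomorphic and positive at $s=\frac12$. By Lemma 5.1, the other factors indexed by $\Omega$ are positive there. So are the local integrals, and so is $\zeta^S(j/2)$ for $j\ge3$. The remaining factor is $\zeta^S(\frac12)<0$.

Thus the right side of (9) is holomorphic and negative at $\frac12$. By the maximum principle, (9) also holds at $s=\frac12$.

At this point the operator on the left is $(1-\mathsf T)\prod_{\xi\ne\xi_1}(1-c_\xi\mathsf T)$, with $0<c_\xi<1$. If $0<c<1$ and $(1-c\mathsf T)b'$ tends to a limit $L$, then $b'$ tends to $L/(1-c)$. Therefore $b_i(\frac12)-b_{i-1}(\frac12)$ tends to a negative limit. For some $C>0$ we get
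$$I(\Psi_H,\tfrac12)\sim-C\,H^{N+n+N/2}\log H\qquad(H=\ell^i\to\infty).$$

By (8), every negative term of this sum comes from a field satisfying $\Sigma$ with $\zeta_{E_p}(\frac12)<0$. Lemma 3.3 with $m=0$ proves Theorem A. ∎

## 6. Toric periods of Weil representations

### Changing the type at a split place

We keep the notation of §2 for one more lemma. It says that the Fourier transform connects every type to the split type.

**Lemma 6.1.** *Let $k$ be non-archimedean and $0<\sigma(\eta)<1$. For every étale algebra $\mathcal E$ of degree $n$, there are $\Psi=f\otimes\Phi$, with $f$ supported on type $\mathcal E$, and a split separable polynomial $p$ such that $O_p(\widehat\Psi,\eta)\neq0$.*

*Proof.* By (L3), choose $\Psi$ with $J(\Psi,\eta^*)\ne0$. Put $\eta_z=\eta|\cdot|^z$ and $\rho=\eta_z|\cdot|^{-1}$, initially with $\mathrm{Re}\,z\ge1$. Write $O[y]=O_p(\widehat\Psi,\eta_z)$ for $p=\prod(x-y_i)$.

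Fix $2\le j\le n$, an element $a\in k^\times$, and distinct non-zero $y_{j+1},\dots,y_n$. Put $y(t)=(0,\dots,0,t,y_{j+1},\dots,y_n)$. We claim that for all small $t$, uniformly in $z$,
$$\big(1-|a|\rho(a)^j\big)\,O[y(0)]=O[y(t)]-|a|\rho(a)^j\,O[y(t/a)].\tag{10}$$

In the integral of Lemma 2.1(a), replace the first $j$ coordinates of $w$ by those of $u_j=\prod_{m>j}(Z-y_m)w$. For small $t$ this is an invertible affine substitution, and the absolute value of its Jacobian is constant. In the new coordinates the test function is locally constant and compactly supported, jointly with $t$ in a small disc. So it is independent of $t$ once $t$ is small enough.

Put $\alpha=U_{j-1,j}$, $\beta=(u_j)_j$ and $\beta'=(u_j)_{j-1}$. By (2),
$$\Delta=\beta\,(\alpha\beta-t\beta')^{j-1}\cdot\prod_{i\le j-2}U_{i,i+1}^i\cdot\prod_{i>j}(u_i)_i .$$
The last two products do not involve $t,\alpha,\beta,\beta'$. It therefore suffices to prove the analogue of (10) for the integrals
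$$F_\phi(t)=\int\phi(\alpha,\beta,\beta')\,\rho(\beta)\,\rho(\alpha\beta-t\beta')^{j-1}\,d\alpha\,d\beta\,d\beta',$$
for finitely many $\phi\in C_c^\infty(k^3)$ that do not depend on $z$.

Let $\phi_a(\alpha,\beta,\beta')=\phi(\alpha,\beta/a,\beta')$. Then $F_{\phi_a}(t)=|a|\rho(a)^jF_\phi(t/a)$. The function $\phi-\phi_a$ vanishes near $\beta=0$. For small $t$ it is therefore invariant under $\alpha\mapsto\alpha+t\beta'/\beta$. So $F_{\phi-\phi_a}(t)=F_{\phi-\phi_a}(0)$, which proves (10).

Apply (10) for $j=n,n-1,\dots,2$, with any elements $a_j\in k^\times$. By (1), applied to $\eta_z^*=\rho^{-1}$, we obtain
$$\prod_{j=2}^n\big(1-|a_j|\rho(a_j)^j\big)\prod_{j=1}^n\gamma(\rho^{-j})\cdot J(\Psi,\eta_z^*)=\sum_ic_i(z)\,O_{p_i}(\widehat\Psi,\eta_z).$$
The sum is finite, the $p_i$ are split and separable, and the $c_i$ are entire. By (L1), this identity continues to $z=0$.

At $z=0$, the factor $\gamma(\rho^{-j})$ has no zero, because $\sigma(\rho^{-j})>0$. It has a pole only if $|\cdot|\rho^j=1$. Such a pole is simple and requires $j\ge2$. In that case take $a_j$ to be a uniformizer, which cancels the pole. Otherwise take $a_j$ with $|a_j|\rho(a_j)^j\ne1$ at $z=0$.

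The left side is then non-zero at $z=0$, so some $O_{p_i}(\widehat\Psi,\eta)$ is non-zero. ∎

### The unitary setting

Let $K/F$ and $\chi$ be as in Theorem C. For an $n$-dimensional hermitian space $W$ over $K$, now let $G=\mathrm U(W)$. Let $\mathfrak g$ be the $F$-space of self-adjoint operators on $W$. It is isomorphic to the Lie algebra of $G$, and its characteristic polynomials have coefficients in $F$. Types are defined as before. We use the Fourier transform
$$\tilde f(Y)=\int f(X)\,\psi(\operatorname{tr}XY)\,dX.$$

Let $\omega$ be the Weil representation of $G(\mathbb A)$ as in [B+], with splitting character $\mu=\chi^{-1}$ and a fixed trace zero element. For $\Phi\in\omega$, let $\theta_\Phi$ be the corresponding theta lift of the trivial character of $\mathrm U(1)$.

Suppose $X\in\mathfrak g(F)$ is regular semisimple and no factor of $F[X]$ contains $K$. Its centralizer $T_X$ is the anisotropic norm one torus of $K\otimes F[X]$. It is admissibly embedded in the sense of [B+], since $W$ is free of rank one over $K[X]$. Put
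$$P_X(\Phi)=\int_{T_X(F)\backslash T_X(\mathbb A)}\theta_\Phi(t)\,dt .$$
We use [B+, Theorems 1.4 and 1.5, Proposition 2.5], with both of their characters $\alpha,\beta$ trivial.

**(P1)** If $P_X\ne0$, then $L(\frac12,\chi_{F[X]})\ne0$.

**(P2)** For $E_0$ as in Theorem C, there are a space $W$ and an embedding of $E_0$ into $\mathfrak g(F)$ whose torus has non-zero period. This embedding is unique up to $G(F)$-conjugacy.

**(P3)** If $E_0=F^n$, then $W$ is an orthogonal sum of $n$ lines that are isomorphic at every place. Indeed, the root number condition of [B+, Theorem 1.4] is the same for each factor.

The next lemma lets us keep a given type at any finite place.

**Lemma 6.2.** *Let $v$ be finite, let $Y_0\in\mathfrak g(F_v)$ be regular semisimple with centralizer $T$, and let $C\subset G(F_v)$ be a compact open subgroup. There are $Y\in F_v^\times Y_0$ and a Schwartz function $f$ supported on the type of $Y_0$ such that $g\mapsto\tilde f(g^{-1}Yg)$ is non-negative, positive at $1$, and supported in $T(F_v)C$.*

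*Proof.* Choose a lattice $\Lambda\subset\mathfrak g(F_v)$ with $\psi(\frac12\operatorname{tr}U^2)=1$ for all $U\in\Lambda$. Put $Y=aY_0$ and $f(X)=\psi(-\operatorname{tr}XY)\,1_{Y+\Lambda^\perp}(X)$. Then
$$\tilde f(Y+U)=\mathrm{vol}(\Lambda^\perp)\,\psi(\operatorname{tr}YU)\,1_\Lambda(U).$$
If $Y+U$ is conjugate to $Y$, then $\operatorname{tr}YU=-\frac12\operatorname{tr}U^2$, so the phase is $1$.

For large $|a|$, the support $a(Y_0+a^{-1}\Lambda^\perp)$ of $f$ has the type of $Y_0$. Also $g^{-1}Y_0g\in Y_0+a^{-1}\Lambda$ then forces $g\in T(F_v)C$, because the orbit map is a closed embedding of $T\backslash G$. ∎

**Lemma 6.3.** *Let $f$ be a Schwartz function on $\mathfrak g(\mathbb A)$. The sum $\sum|f(g^{-1}Xg)|$, taken over those $X\in\mathfrak g(F)$ that preserve no non-zero totally isotropic subspace, is rapidly decreasing on $G(F)\backslash G(\mathbb A)$.*

*Proof.* In a Siegel set write $g=ac$, with $c$ in a fixed compact set and $a$ in a translate of the positive chamber. Only those $X$ in a fixed lattice contribute.

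For each simple root $\alpha$, the element $X$ lies outside the corresponding maximal parabolic subalgebra. Hence $\|a^{-1}Xa\|\gg r:=\max_\alpha\alpha(a)$. We also have $\|a^{-1}Xa\|\gg r^{-O(1)}\|X\|$. These two bounds and the decay of $f$ show that the sum is $O(r^{-\infty})$. ∎

### Proof of Theorem C

Take $W$ and $E_0\subset\mathfrak g(F)$ from (P2). Let $T$ be the torus and $P\ne0$ its period.

Add to $S$ three places that split completely in $K$ and $E_0$, with the cycle types used in §4. It suffices to find one field $E$ for each such $\Sigma$. Indeed, we can exclude any finite list of fields by adding a place that splits completely in all of them, in $K$ and in $E_0$, and requiring it to be inert in $E$.

Write $S=S_1\sqcup S_2$, where $S_1$ consists of the places that split completely in $K$ and $E_0$.

*Step 1: the places in $S_1$.* Here $G(F_v)=\mathrm{GL}_n(F_v)$, $\mathfrak g(F_v)=M_n(F_v)$, and we may take $T$ diagonal. The Weil representation acts on Schwartz functions on $F_v^n$ by $\omega(g)\Phi(w)=\eta(\det g)^{-1}\Phi(g^{-1}w)$, for some $\eta$ with $\sigma(\eta)=\frac12$.

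By the uniqueness of Tate's zeta distributions, every $T(F_v)$-invariant functional is a multiple of
$$\ell_v(\Phi)=\int_{T(F_v)}\Phi(t\mathbf 1)\,\eta(\det t)\,dt,\qquad\mathbf 1=(1,\dots,1)^t .$$
Thus $P=\bigotimes_{v\in S_1}\ell_v\otimes P'$, with $P'\ne0$. For regular diagonal $Y$ with characteristic polynomial $p$,
$$\int_{T\backslash G}\tilde f(g^{-1}Yg)\,\ell_v(\omega(g)\Phi)\,dg=\eta(\Delta(Y,\mathbf 1))^{-1}\,O_p(\tilde f\otimes\Phi,\eta).\tag{11}$$
We have $\tilde f=\widehat{f^t}$, and transposition preserves types. So Lemma 6.1 gives $f_v$ supported on type $\mathcal E_v$, a vector $\Phi_v$, and a regular $Y_v\in E_0\otimes F_v$ for which (11) is non-zero.

*Step 2: the places in $S_2$.* Choose $\Phi'$ with $P'(\Phi')=1$, and put $\Phi=\bigotimes_{v\in S_1}\Phi_v\otimes\Phi'$. The function $m(g)=P'(\omega(g)\Phi')$ on $G(\mathbb A^{S_1})$ is continuous and left invariant under $T(\mathbb A^{S_1})$. For $v\in S_2$, apply Lemma 6.2 with a compact open subgroup fixing $\Phi'$. This gives $f_v$ supported on type $\mathcal E_v$, and a regular $Y_v\in E_0\otimes F_v$.

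*Step 3: a rational point.* For $v\in S$, the function $g\mapsto\tilde f_v(g^{-1}Y_vg)$ on $T(F_v)\backslash G(F_v)$ does not change when $Y_v$ moves slightly in $E_0\otimes F_v$. This is because $\tilde f_v$ is locally constant and the supports stay in a fixed compact set. By weak approximation, we may replace all the $Y_v$ by one generator $Y$ of $E_0$.

*Step 4: the remaining places.* For almost all $v$, the vector $\Phi'$ is fixed by $G(\mathcal O_v)$, and $g^{-1}Yg\in\mathfrak g(\mathcal O_v)$ implies $g\in T(F_v)G(\mathcal O_v)$. The latter holds because two self-dual fractional ideals of the unramified algebra $K\otimes E_0\otimes F_v$ differ by an element of norm one. At these places take $\tilde f_v=1_{\mathfrak g(\mathcal O_v)}$.

At the finitely many other places, including the infinite ones, take for $\tilde f_v$ a non-negative bump function around $Y$. If the supports are small enough, then $\mathrm{Re}\,m(g)>0$ wherever $\tilde f(g^{-1}Yg)\ne0$. Together with Step 1, this gives
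$$\int_{T(\mathbb A)\backslash G(\mathbb A)}\tilde f(g^{-1}Yg)\,P(\omega(g)\Phi)\,dg\ne0.\tag{12}$$

The support of $\tilde f$ is compact, so only finitely many rational characteristic polynomials occur on it. Shrinking the support at one infinite place, we arrange that only $\mathrm{char}(Y)$ occurs.

*Step 5: Poisson summation.* For every $g\in G(\mathbb A)$,
$$\sum_{X\in\mathfrak g(F)}f(g^{-1}Xg)=\sum_{Y'\in\mathfrak g(F)}\tilde f(g^{-1}Y'g).$$

Each $X$ that contributes generates an $S_n$-extension $F[X]$ satisfying $\Sigma$. Its characteristic polynomial is irreducible at a place split in $K$, and hence irreducible over $K$.

Each $Y'$ that contributes has the characteristic polynomial of $Y$. Its invariant subspaces are sums of the non-degenerate, mutually orthogonal subspaces attached to the factors of $E_0$.

So Lemma 6.3 applies to both sides. Since $\theta_\Phi$ has moderate growth, we may integrate both sides against $\theta_\Phi$ and unfold each conjugacy class. By the uniqueness in (P2), only the class of $Y$ survives on the right, and it gives (12). Hence
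$$\sum_{[X]}\ \int_{T_X(\mathbb A)\backslash G(\mathbb A)}f(g^{-1}Xg)\,P_X(\omega(g)\Phi)\,dg\neq0 .$$
Some contributing $X$ therefore has $P_X\ne0$. By (P1), the field $E=F[X]$ has $L(\frac12,\chi_E)\ne0$. ∎

### Proof of Corollary D

Let $K$ be the CM field of $A$, and let $\chi$ be its unitary Hecke character. Then $\chi$ restricts to the quadratic character of $K/\mathbb Q$, and $L(A/E,s)=L(s-\frac12,\chi_E)$.

Since $\chi_\infty(-1)=-1$, some prime $\ell$ has $\chi_\ell(-1)=-1$. Then $\ell$ does not split in $K$, and $\chi_\ell$ does not factor through the norm. So the automorphic representation of $A$ is supercuspidal at $\ell$.

Apply Theorem C with $E_0=\mathbb Q^n$, requiring $\ell$ to split completely in $E$. By (P3), $W$ is definite, so its self-adjoint operators have real eigenvalues. The fields $E=\mathbb Q[X]$ are therefore totally real, and they satisfy $L(A/E,1)\ne0$.

By the choice of $\ell$ and the Jacquet–Langlands correspondence, $A/E$ is a quotient of the Jacobian of a Shimura curve over $E$. For such an elliptic curve, $L(A/E,1)\ne0$ implies that $A(E)$ is finite. This is the Gross–Zagier–Kolyvagin theorem over totally real fields: combine [YZZ] and [Ne], using [FH] to choose an auxiliary CM extension of $E$ different from $KE$.

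Finally, $A$ has only finitely many torsion points of degree at most $n$, and $E/\mathbb Q$ has no intermediate fields. So $A(E)=A(\mathbb Q)$ for all but finitely many of our fields. ∎

## References

[AH] P. Achar, A. Henderson, *Orbit closures in the enhanced nilpotent cone*, Adv. Math. 219 (2008).

[Ah] V. Ahlquist, *Averages of Artin characters and their relation to the Davenport–Heilbronn theorem*, arXiv:2610.01837.

[Al] S. A. Altuğ, *Beyond endoscopy via the trace formula: 1. Poisson summation and isolation of special representations*, Compos. Math. 151 (2015).

[B+] N. Borade, J. Franzel, J. Girsch, W. Yao, Q. Yu, E. Zelingher, *On tori periods of Weil representations of unitary groups*, arXiv:2402.16808.

[BHLS] P. Bakić, A. Horawa, S. D. Li-Huerta, N. Sweeting, *Gross's conjecture: the dihedral case*, arXiv:2510.03476.

[C] S. Cheng, *A global trace formula for reductive Lie algebras and the Harish-Chandra transform on the space of characteristic polynomials*, arXiv:1410.0415; *On the mirabolic trace formula for $\mathfrak{gl}(n)$*, arXiv:2002.08906.

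[DE] T. Deng, M. Espinosa, *Beyond endoscopy for $\mathrm{GL}(3,\mathbb Q)$: isolation of the residual spectrum via Poisson summation*, arXiv:2603.21506.

[FH] S. Friedberg, J. Hoffstein, *Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$*, Ann. of Math. 142 (1995).

[FN] M. Fischer, A. C. Nordentoft, *Diophantine rank stability and non-vanishing of $L$-functions*, arXiv:2606.31646.

[HC] Harish-Chandra, *Fourier transforms on a semisimple Lie algebra I*, Amer. J. Math. 79 (1957).

[J] M. Jutila, *On the mean value of $L(\frac12,\chi)$ for real characters*, Analysis 1 (1981).

[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).

[JZ] H. Jacquet, D. Zagier, *Eisenstein series and the Selberg trace formula II*, Trans. Amer. Math. Soc. 300 (1987).

[L] G. Lustig, *Über die Zetafunktion einer arithmetischen Mannigfaltigkeit*, Math. Nachr. 14 (1955).

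[MR] B. Mazur, K. Rubin, *Diophantine stability* (with an appendix by M. Larsen), Amer. J. Math. 140 (2018).

[Ne] J. Nekovář, *The Euler system method for CM points on Shimura curves*, in *$L$-functions and Galois representations*, LMS Lecture Notes 320 (2007).

[PR] S. Pathak, A. Ray, *Rank stability of elliptic curves in certain non-abelian extensions*, arXiv:2401.13582.

[So] K. Soundararajan, *Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$*, Ann. of Math. 152 (2000).

[SST] A. Shankar, A. Södergren, N. Templier, *Central values of zeta functions of non-Galois cubic fields*, arXiv:2107.10900.

[W1] J.-L. Waldspurger, *Correspondances de Shimura et quaternions*, Forum Math. 3 (1991).

[W2] J.-L. Waldspurger, *Le lemme fondamental implique le transfert*, Compositio Math. 105 (1997).

[Ya] L. Yang, *A coarse Jacquet–Zagier trace formula for $\mathrm{GL}(n)$ with applications*, arXiv:2003.03450.

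[Yu] Z. Yun, *Orbital integrals and Dedekind zeta functions*, in *The legacy of Srinivasa Ramanujan* (2013).

[YZZ] X. Yuan, S.-W. Zhang, W. Zhang, *The Gross–Zagier formula on Shimura curves*, Ann. of Math. Studies 184 (2013).
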